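\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\bx{\bar x}
\def\by{\bar y}
\def\one{\mathbf{1}}

\title[Taut foliations and almost alternating links]{Taut foliations of branched double covers of almost alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The L-space conjecture predicts that an irreducible rational homology $3$-sphere carries a co-oriented taut foliation exactly when it is not an L-space. We prove this for the branched double covers of all almost alternating links, and hence of all links of Turaev genus one. We also determine which of these covers are L-spaces, by an inequality for integer-valued functions on the black graph and on the white graph.
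\end{abstract}

\maketitle

\section{Introduction}

Branched double covers have been a testing ground for Heegaard Floer homology since Ozsv\'ath and Szab\'o \cite{OSbr} showed that the cover $\Sigma(L)$ of a non-split alternating link is an L-space, that is, a rational homology sphere with $\widehat{HF}$ as small as possible. For other links there are models built from the spanning trees of the black graph. One is due to Greene \cite{Gr}. Another is due to Baldwin, Ozsv\'ath and Szab\'o, and D.~Kriz and I.~Kriz \cite{KK} proved that its cohomology is a link invariant. Their paper closes by proposing this invariant as a means of finding L-spaces. The spanning tree complex of an alternating projection has no differential. The first case with a differential is that of an \emph{almost alternating} projection \cite{Ad}, in which one crossing of an alternating projection has been changed. Both L-spaces and non-L-spaces occur there.

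Much of the interest in L-spaces comes from the conjecture of Boyer, Gordon and Watson \cite{BGW} and Juh\'asz \cite{Ju}. It asserts that three properties of an irreducible rational homology sphere are equivalent: not being an L-space, carrying a co-oriented taut foliation, and having a left-orderable fundamental group. An L-space carries no such foliation \cite{OSgen,Bo,KR}. The converse is known for Seifert manifolds \cite{LS,BGW} and graph manifolds \cite{BC,HRRW}. Beyond these, the evidence consists mainly of census computations \cite{Du} and surgeries on special knots and links; see \cite{Kr,Nie,SZ,LN} for recent results.

In this paper we prove the converse for the branched double cover of every almost alternating link (Theorem \ref{tmain}). Nothing is assumed about the alternating part of the projection. The class contains the Seifert manifolds over $S^2$, the covers of all but at most two of the non-alternating prime knots with up to $11$ crossings (see \cite{Ja}), and all Dehn fillings of the double cover of an alternating tangle. We also decide which of these manifolds are L-spaces (Theorem \ref{tL}). We do not treat left-orderability.

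We use two main outside results. One is the theorem of J.~Rasmussen and S.~Rasmussen \cite{RR} which reads off L-space fillings from the Turaev torsion. The other is Massoni's construction of a taut foliation from a pair of contact structures \cite{Ma}; the use of such pairs in Dehn filling problems is due to him and to Massoni and Zung \cite{MZ}. Our contribution is to connect the two. The torsion of a non-L-space yields a tiling of a rectangle by integer rectangles which are almost squares, and we build the contact structures from such tilings.

Section \ref{sprel} fixes notation and states the results. Section \ref{sL} identifies the L-spaces. Section \ref{stile} turns a marked tiling into a pair of plane fields. Section \ref{smin} finds suitable tilings for a projection with the fewest crossings, and Section \ref{sex} gives examples.

\section{Notation, and statement of the results}\label{sprel}

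Let $G^+\subset S^2$ be a $2$-connected graph with at least two edges and no loops. Multiple edges are allowed. Deleting an edge $e_0=uv$ leaves a \emph{network} $G$ with terminals $u,v$. We draw $u$ at the top and $v$ at the bottom. The faces adjacent to $e_0$ then lie to the left and to the right of $G$, and we call them $f_L$ and $f_R$. They are the terminals of the dual network $G^*$. An oriented edge $e$ runs from $e^-$ to $e^+$. When the picture is turned so that $e$ points down, we see a face $l(e)$ on its left and a face $r(e)$ on its right.

A \emph{potential} is a function $g$ on the vertices with $g(v)=0$. Its \emph{voltage} is $g(u)$, and $dg(e)=g(e^-)-g(e^+)$. A \emph{flow} is an antisymmetric function $w$ on oriented edges which is conserved at all vertices but $u,v$. Its \emph{value} is the net outflow at $u$. The flows of $G$ are the differentials of the potentials of $G^*$, and conversely. If $w$ has value $i$ and $g$ has voltage $j$, summation by parts gives
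\begin{equation}\label{earea}
\sum_e w(e)\,dg(e)=ij.
\end{equation}
Sums run over the edges of $G$, each with a fixed orientation. There is a unique potential of voltage $1$ for which $dg$ is a flow. The value of that flow is the \emph{conductance} $C(G)$, a positive rational number, and $C(G^*)=1/C(G)$.

Define
$$E(g)=\sum_e\frac{|dg(e)|\,(|dg(e)|+1)}{2},$$
and let $F_G(n)$ be the minimum of $E$ over integer potentials of voltage $n$. We call $G$ \emph{wide} if
\begin{equation}\tag{W}
F_G(n)>\frac{n(n+3)}{2}\quad\text{for some } n\ge1.
\end{equation}

Take the alternating projection with black graph $G^+$ and change the crossing at $e_0$. Let $Y(G)$ be the branched double cover of the resulting link. We ignore its orientation, so that $Y(G^*)=Y(G)$. It is a rational homology sphere exactly when $C(G)\ne1$, as one sees from Lemma \ref{lpres} below. By a taut foliation we always mean a co-oriented one, with $C^1$ leaves and a continuous tangent plane field.

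\begin{theorem}\label{tmain}
Let $L$ be an almost alternating link, or more generally a link of Turaev genus at most one. Suppose that $\Sigma(L)$ is an irreducible rational homology sphere. Then $\Sigma(L)$ carries a taut foliation if and only if it is not an L-space.
\end{theorem}

\begin{theorem}\label{tL}
Let $G$ be a network with $C(G)\neq1$. Then $Y(G)$ fails to be an L-space if and only if both $G$ and $G^*$ are wide.
\end{theorem}

We now describe $Y(G)$. Remove a small ball around each crossing. The projection sphere cuts what remains into two copies of a ball $P$. The boundary of $P$ is divided into a black face for each vertex of $G^+$, a white face for each face of $G^+$, and a square for each edge. The part $W$ of $Y(G)$ lying over the complement of the balls consists of four copies $P_{\alpha\beta}$ of $P$, with $\alpha,\beta=\pm$. Here $P_{+\beta}$ is glued to $P_{-\beta}$ along the white faces, and $P_{\alpha+}$ to $P_{\alpha-}$ along the black faces. The four squares belonging to $e$ form a boundary torus $T_e$. We write $T_0$ for $T_{e_0}$.

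Put the base point in $P_{--}$. For a vertex $p$, let $A_p$ be the loop which enters $P_{-+}$ through the face $v$ and returns through the face $p$. For a face $f$, let $B_f$ enter $P_{+-}$ through $f_R$ and return through $f$. Thus $A_v=B_{f_R}=1$, and
$$\mu_e=A_{e^+}^{-1}A_{e^-},\qquad \lambda_e=B_{r(e)}^{-1}B_{l(e)}$$
form a basis of $\pi_1(T_e)$. The two smoothings at $e$ lift to the fillings along $\mu_e$ and $\lambda_e$, and the two crossings lift to the fillings along $\mu_e\pm\lambda_e$. In an alternating projection the sign is the same at all crossings, and after a mirror reflection it is minus.

Let $M=M(G)$ be $W$ with each $T_e$, $e\ne e_0$, filled along $\mu_e-\lambda_e$. On $\partial M=T_0$ put $\mu=A_u$ and $\lambda=B_{f_L}$. If $e_0$ runs from $u$ to $v$, then $\mu_{e_0}=\mu$ and $\lambda_{e_0}=-\lambda$. Since this crossing has been changed,
$$Y(G)=M(\mu-\lambda).$$
The fillings $M(\mu)$ and $M(\lambda)$ come from connected alternating projections, so they are L-spaces \cite{OSbr}. The following is a form of a familiar presentation (compare \cite{Gr,BGW}).

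\begin{lemma}\label{lpres}
$M$ is simple homotopy equivalent to the presentation complex with generators $A_p$ $(p\ne v)$ and $B_f$ $(f\ne f_R)$, and one relator $\mu_e\lambda_e^{-1}$ for each edge of $G$.
\end{lemma}

\begin{proof}
Collapse $P_{++}$ from its square on $\partial M$. The other three copies of $P$ form a handlebody whose fundamental group is free on the given generators. Each filling solid torus now meets this handlebody in $T_e$ minus a disk. Attaching it is therefore the same as attaching a $2$-handle along its meridian.
\end{proof}

\section{The L-spaces}\label{sL}

Call a potential \emph{monotone} if $0\le g\le g(u)$ and each non-empty set $\{g\ge k\}$ or $\{g\le k\}$ spans a connected subgraph.

\begin{lemma}\label{ltight}
Let $G$ be wide, and let $n+1$ be the least integer satisfying \textup{(W)}. Let $g$ be an integer potential of voltage $n$ with $E(g)=F_G(n)$. Call an integer flow $w$ \emph{admissible} if it has value $n+3$, and
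$$w\,dg\ge0,\qquad |w|\le|dg|+1$$
on every edge. Then $g$ is monotone, admissible flows exist, and every admissible flow has $|w|=|dg|+1$ wherever $dg\ne0$.
\end{lemma}

\begin{proof}
If $g$ left the interval $[0,n]$, truncating it would decrease $E$. So would lowering by $1$ a component of $\{g\ge k\}$ which misses $u$, or raising a component of $\{g\le k\}$ which misses $v$. Hence $g$ is monotone.

We have $E(g)\le n(n+3)/2$. If a set $S$ of vertices contains $u$ but not $v$, then
$$E(g+\one_S)-E(g)\ge F_G(n+1)-F_G(n)\ge n+3.$$
An edge leaving $S$ contributes $|dg|+1$ to the left side if $g$ does not increase along it, and a negative amount otherwise. So the max-flow min-cut theorem gives an admissible flow. For any admissible flow, \eqref{earea} gives
$$n(n+3)=\sum|w||dg|\le\sum(|dg|+1)|dg|=2E(g)\le n(n+3),$$
and the last claim follows.
\end{proof}

Let $H=H_1(M)$, and let $K_e\in H$ be the common class of $\mu_e$ and $\lambda_e$. Put
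$$Z=\Big\{\sum_e s_eK_e:\ s_e\in\{0,1\}\Big\},\qquad \nu=\mu+\lambda .$$
For integers $z_e,i,j$, we claim that
\begin{equation}\label{erel}
\sum z_eK_e=i\mu-j\lambda\iff z=w-dg
\end{equation}
for some integer flow $w$ of value $i$ and some integer potential $g$ of voltage $j$. Indeed, by Lemma \ref{lpres} the left side holds exactly when there are integers $c_e$ with
$$\sum(z_e+c_e)(A_{e^-}-A_{e^+})=iA_u,\qquad \sum c_e(B_{l(e)}-B_{r(e)})=jB_{f_L}$$
in the free abelian group on the generators. These equations say that $z+c$ is a flow of $G$ of value $i$, and that $c$ is a flow of $G^*$ of value $j$.

Call $(i,j)$ \emph{realized} if $i\mu-j\lambda\in Z-Z$. By \eqref{erel}, this means that there are such $w,g$ with $|w-dg|\le1$. In that case $w\,dg\ge0$ on every edge, so $ij\ge0$ by \eqref{earea}. Taking $j=-i$, we find:
\begin{equation}\label{eline}
\text{each coset of $\Z\nu$ contains at most one point of $Z$.}
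\end{equation}
Note that $\nu$ has infinite order. The potential defining $C(G)$, together with its dual, gives a homomorphism $\phi:H\to\Z$ with $\phi(\mu)>0$ and $\phi(\lambda)=C(G)\phi(\mu)$.

\begin{lemma}\label{lwide}
$G$ is wide if and only if some realized pair has $j\ge0$ and $i\ge j+3$.
\end{lemma}

\begin{proof}
If $G$ is wide, Lemma \ref{ltight} realizes $(n+3,n)$.

For the converse we reverse directed paths and cuts, as in \cite{Gi}. Given $x=\sum s_eK_e\in Z$, reverse the orientation of the edges with $s_e=1$. If there is now a directed path from $u$ to $v$, changing the $s_e$ along it shows that $x+\mu\in Z$. If not, all boundary edges of the set reachable from $u$ point inward, and changing the $s_e$ on them shows that $x-\lambda\in Z$. So we can walk indefinitely in $Z$ by steps $\mu$ and $-\lambda$, which are equal modulo $\nu$. Suppose $x$ and $x+i\mu-j\lambda$ lie in $Z$, with $j\ge0$ and $i\ge j+3$. By \eqref{eline}, the walk from $x$ reaches the second point after $i$ steps of the first kind and $j$ of the second.

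Take a shortest stretch of this walk in which steps of the first kind are in excess by $3$. Along it the excess is $0,1,2,1,2,\dots,1,2,3$. Measured from its beginning, the stretch therefore visits the pairs $(k+2,k)$ for $0\le k<m$, and ends at $(m+3,m)$, for some $m\ge0$. By \eqref{erel} these pairs are realized by some $(w_k,g_k)$, $0\le k\le m$, with $w_k(e)-dg_k(e)\in\{0,\sigma_e\}$. The signs $\sigma_e=\pm1$ depend only on the $s_e$ at the beginning of the stretch.

Put $E_\sigma(g)=\frac12\sum dg(e)(dg(e)+\sigma_e)$, so that $0\le E_\sigma\le E$ on integer potentials. For an integer potential $g$, with $d=dg-dg_k$, we have
$$E_\sigma(g)-E_\sigma(g_k)-\sum w_kd=\tfrac12\sum(d^2\pm d)\ge0.$$
By \eqref{earea}, $E_\sigma(g_{k+1})\ge E_\sigma(g_k)+k+2$ for $k<m$, and $E_\sigma(g)\ge E_\sigma(g_m)+m+3$ for every $g$ of voltage $m+1$. Adding these inequalities gives $F_G(m+1)>(m+1)(m+4)/2$.
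\end{proof}

Expand the Turaev torsion $\tau$ of $M$ as a series in the direction of increasing $\phi$. Since $M$ has two L-space fillings, the following facts from \cite[Section 1]{RR} apply. Every coefficient of $\tau$ is $0$ or $1$. Its support $S_\tau\subset H$ contains every $x$ with $\phi(x)\gg0$, and no $x$ with $\phi(x)\ll0$. Let $D$ be the set of classes in $H_1(\partial M)$ whose image in $H$ has the form
$$x-y,\qquad x\notin S_\tau,\quad y\in S_\tau,\quad\phi(x)>\phi(y).$$
If $D$ is empty, the set $\cL$ of L-space filling slopes consists of all slopes except the rational longitude. Otherwise $\cL$ is a closed interval whose endpoints are consecutive slopes of elements of $D$.

\begin{lemma}\label{lsupp}
After translating $\tau$, we have $Z=\{x\notin S_\tau:\ x+\nu\in S_\tau\}$.
\end{lemma}

\begin{proof}
In the Fox matrix of Lemma \ref{lpres}, the row of $e$ has entries $\pm A_{e^+}^{-1}$ in the columns $e^\mp$, and $\pm B_{r(e)}^{-1}$ in the columns $r(e),l(e)$. Multiply each column by its generator. The entries in the columns $e^-,e^+,r(e),l(e)$ become $K_e,-1,1,-K_e$. Let $\Delta_\mu$ and $\Delta_\lambda$ be the determinants obtained by omitting the column of $u$ and of $f_L$, respectively. Both are supported in $Z$. By the Fox calculus formula for torsion \cite[Chapter II]{Tu}, a single translate of $\tau$ satisfies
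$$(1-\mu^{-1})\tau=\pm\Delta_\mu,\qquad(1-\lambda^{-1})\tau=\pm\Delta_\lambda .$$

Expand $\Delta_\lambda$ along the vertex columns. Up to units, the minors in these columns are those of the incidence matrix of $G$, so only spanning trees $T$ of $G$ contribute. The minor of $T$ is $\pm\prod K_e$, taken over the edges of $T$ which point towards $v$. The complementary minor involves only edges outside $T$. In additive notation, $\mu=\sum\pm K_e$ over the path in $T$ from $u$ to $v$, with a plus sign exactly for the edges pointing towards $v$. Hence $\mu^{-1}\Delta_\lambda$ is also supported in $Z$, and so is
$$(1-\nu^{-1})\tau=\pm\Delta_\mu\pm\mu^{-1}\Delta_\lambda.$$
Thus $x\in Z$ whenever exactly one of $x,x+\nu$ lies in $S_\tau$. Every coset of $\Z\nu$ begins outside $S_\tau$ and ends inside it, so \eqref{eline} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tL}]
By duality we may assume $C=C(G)<1$. A large integral multiple of the potential defining $C$, with $w=dg$, realizes a pair with $j\ge i+3$ and $i\geq 0$. So $G^*$ is wide by Lemma \ref{lwide}.

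Parametrize slopes as $\mu-s\lambda$. The set $\cL$ contains $s=0$ and $s=\infty$, and misses the rational longitude $s=1/C>1$. The manifold $Y(G)$ is the filling $s=1$.

If $Y(G)$ is not an L-space, then $\cL$ has an endpoint in $[0,1)$. So $x-y=a\mu-b\lambda$ for some $x\notin S_\tau$, $y\in S_\tau$ and integers $a>b\ge0$. By Lemma \ref{lsupp}, $x+k\nu$ and $y-k'\nu$ lie in $Z$ for some $k\ge0$ and $k'\ge1$. Hence $(i,j)=(a+k+k',\,b-k-k')$ is realized. It has $i-j\ge3$, and $j\ge0$ because $ij\ge0$. So $G$ is wide.

If $G$ is wide, take $x,x'\in Z$ with $x-x'=i\mu-j\lambda$, $j\ge0$ and $i\ge j+3$. Then $x\notin S_\tau$ and $x'+\nu\in S_\tau$, so $(i-1)\mu-(j+1)\lambda\in D$. Its slope lies in $(0,1)$ and cannot be interior to $\cL$. Hence $1\notin\cL$.
\end{proof}

\noindent{\bf Comment:} The determinants $\Delta_\mu$ and $\Delta_\lambda$ are sums over the spanning trees of $G^+$ which do and do not contain $e_0$. These are the bases of the two terms of the complex studied in \cite{KK}.

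\section{The tiling construction}\label{stile}

A \emph{positive} (resp.\ \emph{negative}) \emph{confoliation} is a smooth co-oriented plane field $\ker\omega$ with $\omega\wedge d\omega\ge0$ (resp.\ $\le0$). A \emph{taut pair} consists of a positive and a negative confoliation such that every point lies on a closed curve positively transverse to both.

\begin{theorem}[Eliashberg--Thurston, Massoni]\label{tpair}
A rational homology sphere with a taut pair carries a taut foliation.
\end{theorem}

Indeed, by \cite[Theorem 2.4.1]{ET} the two confoliations can be $C^0$-approximated by a positive and a negative contact structure. Finitely many compact families of closed transversals cover the manifold, so close approximations still form a taut pair. A taut pair of contact structures yields a taut foliation by \cite[Theorem C]{Ma}.

We begin with foliations of the torus $T=\R^2/\Z^2$, with coordinates $(\bx,\by)$. Call a smooth foliation \emph{increasing} if it is defined, and co-oriented, by a form $d\by-s\,d\bx$ with $s>0$. It is then positively transverse to the closed lines of direction $(-1,1)$, which we call the \emph{circles}. For a positive rational $r$, write $\cF>r$ if for some point $z\in\R^2$ and some lattice vector $\kappa$ of slope $r$ with positive entries, the leaf through $z$ passes strictly above $z+\kappa$. Define $\cF<r$ in the same way, with ``below''.

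\begin{lemma}\label{lcollar}
Let $\cF_0,\cF_1$ be increasing, with $\cF_0<r$ and $\cF_1>r$. Then $T\times[0,1]$ has a confoliation which is positively transverse to the circles, and is the product of $\cF_k$ with an interval near $T\times\{k\}$. Its sign does not depend on the data. If both inequalities are reversed, so is the sign.
\end{lemma}

\begin{proof}
Put $\theta=\bx+\by$ and $z=\by-r\bx$, and write $\cF_k$ as $dz=a_k\,d\theta$. The foliation $dz=(a_1-c)\,d\theta$ has rotation number $\ge0$ in these coordinates for small $c>0$, and $<0$ for large $c$. So for some $c>0$ it has a closed leaf of slope $r$. Straighten that leaf by an isotopy along the circles. Then $a_1$ is at least some $\eta>0$ on an annulus $|z|\le\delta$.

A change of $z$ to $\psi(z)$ is again an isotopy along the circles, and it multiplies $a_1$ by $\psi'$. Use it to compress the complement of the annulus. For any $\epsilon>0$ we obtain $a_1\ge\eta$ outside a thin annulus, and $a_1>-\epsilon$ inside it. In the same way, after decreasing $\eta$, we obtain $a_0\le-\eta$ outside another thin annulus, and $a_0<\epsilon$ inside it. Take $\epsilon<\eta$, and translate along the circles to make the thin annuli disjoint. Then $a_0<a_1$ everywhere.

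On the outer thirds of $T\times[0,1]$, take the foliations traced out by these isotopies. On the middle third, take the kernel of $dz-a_t\,d\theta$, where $a_t$ passes smoothly from $a_0$ to $a_1$ with $\partial a_t/\partial t\ge0$.
\end{proof}

We orient $T\times[0,1]$ so that this sign is positive. The linear foliation of slope $1$ is $>r$ for $r<1$, and $<r$ for $r>1$. It extends by meridian disks over a solid torus attached with slope $1$, and the circles extend to a Seifert fibration transverse to the disks.

Now give the edges of $G$ positive weights $c_e$, and let $y$ be a potential of positive voltage for which $c\,dy$ is a flow. Suppose that $dy$ vanishes on no edge. Direct the edges downward, and define $x$ on faces by $x(f_L)=0$ and $x(r(e))-x(l(e))=c_e\,dy(e)$. By \cite{BSST}, the rectangles
$$R_e=[x(l(e)),x(r(e))]\times[y(e^+),y(e^-)]$$
tile a rectangle $R$. We call this a \emph{tiling} of $G$. Vertices appear as horizontal segments and faces as vertical segments. Those of $u,v,f_L,f_R$ are the sides of $R$, and we call the others \emph{walls}. Each end of a wall lies in the interior of a perpendicular wall, or on $\partial R$. By a \emph{line} we mean a horizontal or vertical segment across $R$ which misses all corners of tiles.

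\begin{proposition}\label{ptile}
Suppose a tiling of $G$ is given, together with
\begin{enumerate}
\item $i\ge2$ vertical and $j\ge0$ horizontal lines, such that the numbers $i_e,j_e$ of these meeting $R_e$ satisfy $i_e\le j_e+1$ for all $e$;
\item a second set of $m\ge2$ horizontal lines, no two of which meet the same tile.
\end{enumerate}
Then $M(G)$ has a taut pair $(\zeta_+,\zeta_-)$ which near $\partial M$ is the product of an interval with increasing foliations
$$\cF_+>\frac{i-1}{j+1},\qquad \cF_-<\frac1{m-1}.$$
Here $\partial M$ is identified with $T$ so that $\mu=(0,1)$ and $\lambda=(-1,0)$.
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates on $W$.} On each wall choose a smooth function $d$ with values in $[-\frac12,0]$, which is zero near the ends and negative wherever another wall ends on it. Cut $R\times[-1,1]$ open along the sets $\{(z,t):t\ge d(z)\}$, with $z$ in a wall. The result is a ball. Its boundary consists of the squares $R_e\times\{1\}$, the square $R\times\{-1\}$, the four sides, and one disk for each wall. That disk is formed by the two banks of the cut, joined along the curve $t=d(z)$, which we call a \emph{fold}. These pieces meet in the same pattern as the squares and faces of $P$, with $R\times\{-1\}$ as the square of $e_0$. We identify the ball with $P$.

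On $P_{\alpha\beta}$ put $\bx=\alpha x$ and $\by=\beta y$. In the coordinates $(\bx,\by,t)$ all gluings are translations, so these are local coordinates on $W$ away from the folds. Near a fold they present $W$ as the double cover of an open set of $\R^3$, branched along a smooth curve. On that curve one of $\bx,\by$ is constant and the other is a parameter. Hence $d\by-d\bx$ is a smooth, nowhere vanishing closed form on all of $W$, and the folds are closed curves transverse to its kernel.

The torus $T_e$ is a $2\times2$ array of copies of $R_e$, and $T_0$ is such an array of copies of $R$. Rescaling the two axes identifies each torus with $T$. Then $\mu_e=(0,1)$ and $\lambda_e=(-1,0)$, and likewise for $\mu,\lambda$. So all our fillings have slope $1$.

Let $\Gamma\subset R$ be the union of the boundaries of the tiles. Let $s$ be any positive smooth function on the four copies $R_{\alpha\beta}$ of $R$ which equals $1$ near $\Gamma$. Then $d\by-s\,d\bx$ defines a smooth foliation of $W$, since $s$ does not depend on $t$. It is increasing on each boundary torus.

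\emph{Step 2: the choice of $s$.} Number the vertical lines in (1) by $k=1,\dots,i$ from left to right. The horizontal lines in (1) cut $R$ into bands, numbered $l=0,\dots,j$. Choose $\delta>0$ so that distinct parallel lines and sides of tiles have coordinates more than $10\delta$ apart. A \emph{patch} in $R_{\alpha\beta}$ is the rectangular $\delta$-neighborhood of the part of line $k$ in band $l$, where
$$(-1)^{k+l}=\beta .$$
For large $N$, choose $s$ so that $s\ge1$ on the patches, and $s\le1$ at distance $\ge\delta$ from them. Outside the $1/N$-neighborhood of $\Gamma$, require $s=N$ and $s=1/N$ on these two sets, respectively. The leaves then climb staircases, like the extremal circle maps of \cite{JN,CW}.

The vertical circle of $T_0$ is divided into $2j+2$ arcs, indexed by $(l,\beta)$. Their signs $(-1)^l\beta$ alternate around the circle. Line $k$ has patches over exactly the arcs of sign $(-1)^k$. Consider a leaf which approaches line $k$ at or above the bottom of such an arc. For large $N$, it leaves the $\delta$-neighborhood of the line strictly above the top of the arc. In one horizontal revolution a leaf meets, among others, the lines
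$$1,2,\dots,i-1,i,i-1,\dots,2,$$
whose parities alternate cyclically. So a leaf starting at the bottom of an arc of sign $-1$ climbs past $2i-2$ arcs per revolution. After $2j+2$ revolutions we see that the foliation on $T_0$ is $>(i-1)/(j+1)$.

The vertical circle of $T_e$ is likewise divided into $2j_e+2$ arcs with alternating signs. One horizontal revolution meets the $i_e$ lines through $R_e$ in increasing and then in decreasing order. It therefore splits into at most $\max(1,2i_e-1)\le2j_e+1$ stretches, in each of which all lines have the same parity. During such a stretch, every second arc has no patches, and a leaf within $\delta$ of the midpoint of such an arc rises by only $O(1/N)$. Leaves do not cross. So a leaf which begins the stretch at or below the midpoint of any arc ends it strictly below the midpoint of the next arc. It follows that the foliation on $T_e$ is $<(2j_e+1)/(2j_e+2)$.

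This number is less than $1$. Attach a collar $T_e\times[1,2]$, and apply Lemma \ref{lcollar} to pass to the linear foliation of slope $1$. Then attach the solid torus, foliated by disks. This defines the positive confoliation $\zeta_+$.

For $\zeta_-$, exchange the roles of the two axes, and use the $m$ lines in (2) with no lines in the other direction. We obtain a foliation of the same form which is $<1/(m-1)$ on $T_0$ and $>2$ on each $T_e$. Lemma \ref{lcollar} extends it to a negative confoliation.

\emph{Step 3: closed transversals.} In the collars and solid tori, use the circles and Seifert fibers. On the folds, use the folds themselves. On the rest of $W$, the vector field $V=\partial_{\by}-\partial_{\bx}$ is positively transverse to both plane fields, tangent to $\partial W$, and volume preserving. The orbits which hit a fold have measure zero, so recurrent points are dense by Poincar\'e's theorem. Given a point $p$ off the folds and a small $\epsilon>0$, there is therefore an orbit segment which starts arbitrarily near $p+\epsilon V$ and ends arbitrarily near $p-\epsilon V$. Close it up through $p$ by an arc nearly parallel to $V$.
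\end{proof}

\section{Minimal projections}\label{smin}

Proposition \ref{ptile} needs both sets of lines in one tiling. Theorem \ref{tL} does not provide this by itself, and we shall have to use irreducibility. First we pass from integer data to tilings.

\begin{lemma}\label{lapprox}
Let $g$ be a monotone integer potential, and let $w$ be an integer flow of positive value, without directed cycles, such that $w\,dg\ge0$. Then $G$ has tilings for which $(y,c\,dy)$ is arbitrarily close to $(g,w)$.
\end{lemma}

In such a tiling, $R_e$ meets $|w(e)|$ of the vertical lines at half-integer coordinates, and $|dg(e)|$ of the horizontal ones.

\begin{proof}
Choose a potential $g_1$ which strictly decreases along $w$. Since $g$ is monotone, a component of a level set has an edge leading up unless it contains $u$, and an edge leading down unless it contains $v$. So each edge with $dg\ne0$ lies on a walk from $u$ to $v$ along which $g$ does not increase. The sum of such walks is a flow $w_1$ with $w_1\,dg>0$ wherever $dg\ne0$.

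Put $y_0=g+\epsilon g_1$ and $w_0=w+\epsilon w_1$. Call an edge null if $w=dg=0$ on it. Set $c=1$ on null edges and $c=w_0/dy_0$ on the others. For small $\epsilon>0$ we have $c>0$, and both $c$ and $1/c$ are $O(1/\epsilon)$. Let $y=y_0+\rho$ be the potential with the same voltage for which $c\,dy$ is a flow. Since $\rho$ has voltage $0$, \eqref{earea} gives
$$\sum c\,(d\rho)^2=\sum(w_0-c\,dy_0)\,d\rho .$$
Only null edges contribute on the right, with coefficients $O(\epsilon)$. So the left side is $O(\epsilon^2)$, and $d\rho$ and $c\,d\rho$ are $O(\sqrt\epsilon)$. Finally, by $2$-connectivity each edge lies on a path from $u$ to $v$. Hence $dy(e)$ is a non-zero rational function of the weights, and a small change of $c$ makes all $dy(e)$ non-zero.
\end{proof}

For the rest of this section, $Y$ is an irreducible rational homology sphere which is not an L-space, and which is the branched double cover of a link with an almost alternating projection. Among all such links and projections, we choose one with the fewest crossings. The projection is connected, since $b_1(Y)=0$. Non-split alternating links give L-spaces and $Y$ is irreducible, so:
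\begin{equation}\label{emin}
\parbox{4.2in}{The link is not the connected sum of a non-split alternating link and a link having a smaller almost alternating projection.}
\end{equation}
In particular the black graph is $2$-connected, and $Y=Y(G)$ for a network $G$. Both $G$ and $G^*$ are wide by Theorem \ref{tL}. The move in the next proof is the untongue move of Tsukamoto \cite{Ts}.

\begin{lemma}\label{ldist}
In $G$ or in $G^*$, the terminals are at distance at least $3$.
\end{lemma}

\begin{proof}
The distance in $G^*$ is the least size of a cut separating $u$ from $v$. It is not $1$, for then $F_G(n)\le n(n+1)/2$ for all $n$. Dually, the distance in $G$ is not $1$. Suppose both distances are $2$. A path of length $2$ and a cut of size $2$ share exactly one edge, say $up$. So the path is $up,pv$, and the cut is $\{up,e\}$.

The side of the cut containing $u$ is a single vertex, or a network in series with $e$. A flype moves $e$ next to $u$. Then $u$ is trivalent, with edges $e_0$, $up$ and, say, $uq$. A Reidemeister 3 move replaces this star by a triangle, in which $vp$ and $vq$ have the crossing type of $e_0$, and $pq$ has the ordinary type. After another flype, a Reidemeister 2 move cancels the new edge $vp$ against the old edge $pv$. The result is an almost alternating projection with two crossings fewer, a contradiction.
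\end{proof}

Replacing $G$ by $G^*$ if necessary, we assume that $u$ and $v$ are at distance at least $3$. Their sets of neighbors $N(u)$ and $N(v)$ are then disjoint. Fix $n$ and $g$ as in Lemma \ref{ltight}. A \emph{conflict} of a flow is a pair $(b,a)$ with $b\in N(v)$ and $a\in N(u)$, such that some path runs from $b$ to $a$ along the flow.

\begin{lemma}\label{lconf}
There is an admissible flow with no directed cycles and no conflicts.
\end{lemma}

\begin{proof}
Remove the directed cycles from an admissible flow, apply Lemma \ref{lapprox}, and direct all edges downward in the resulting tiling. This orientation is acyclic, $dg\ge0$ on it, and every edge lies on a directed path from $u$ to $v$. Each face other than $f_L,f_R$ is bounded by two directed paths. Write $p\succeq q$ if there is a directed path from $p$ to $q$.

A \emph{system} is a family of $n+3$ directed paths from $u$ to $v$ whose sum is admissible. By Lemma \ref{ltight}, systems exist, and an edge which is used at all is used exactly $dg+1$ times. Suppose $a\in N(u)$ lies on a path of a system, while no edge $ua$ is used. Then we may \emph{shortcut} that path, replacing its initial part by an edge $ua$. The same applies at $v$. Shortcuts decrease the total length and create no conflicts. Call a system \emph{reduced} if no shortcut is possible.

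Take a reduced system, and suppose it has a conflict $(b,a)$. Then there are used edges $e_a=ua$ and $e_b=bv$. Decompose the flow again so that one path $\pi$ passes through $b$ and then $a$. It contains neither $e_a$ nor $e_b$. No directed path contains both of these edges, and together they are used
$$(n-g(a)+1)+(g(b)+1)\ge n+2$$
times. Therefore
\begin{equation}\label{eall}
\text{every path other than $\pi$ contains exactly one of $e_a,e_b$.}
\end{equation}
In particular, each vertex of $N(u)$ on the system is $a$ or is $\succeq b$. Each vertex of $N(v)$ on the system is $b$ or is $\preceq a$.

Call a new system an \emph{improvement} if it leaves $b$ only along $e_b$, and contains a path through $e_a$ and a path through $e_b$ made of previously used edges. We claim that reducing an improvement gives a system without conflicts. By the last paragraph, the path through $e_a$ is never shortcut at $u$, and the path through $e_b$ is never shortcut at $v$. So both edges stay in use. Let $(b',a')$ be a conflict of the reduced system, and apply \eqref{eall} to it. If $a\ne a'$, a path through $e_a$ must visit $b'$, so $a\succeq b'$. Likewise, if $b\ne b'$, then $a'\succeq b$. Since $b'\succeq a'$, we get $a\succeq b$ unless $(b',a')=(b,a)$. The former contradicts acyclicity, and the latter contradicts the definition of an improvement. This proves the claim.

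It remains to find an improvement. The endpoints of $e_a$ and $e_b$ alternate along $\pi$, so these edges lie on opposite sides of $\pi$. Say $e_a$ is on the left. Let $f$ be the face to the right of $e_a$, and $f'$ the face to the left of $e_b$.

\emph{Suppose $e_a$ does not border $f_L$.} Let $\rho=e_a+\pi[a,v]$. The interior vertices of $\pi[u,a]$ lie to the right of $\rho$. A directed path starting with the leftmost edge at $u$ cannot reach them, since it would first meet $\rho$ at a vertex $\preceq a$. By \eqref{eall}, that edge is unused. Follow such a path $\gamma$ until it first meets the system again, at a vertex $z$. By \eqref{eall}, $z$ lies on $\pi[a,v]$ or on a path $\sigma$ through $e_a$. In the first case replace $\pi$ by $\gamma+\pi[z,v]$. In the second, replace $\pi$ and $\sigma$ by $\rho$ and $\gamma+\sigma[z,v]$. Either change is an improvement.

\emph{Suppose $b$ is not on $f$.} Choose $\pi$, for the given flow, so that the disk bounded by $e_a$ and $\pi[u,a]$ is minimal. No used edge lies inside this disk. Indeed, by acyclicity such an edge is on no path through $e_a$, so it is on a path through $e_b$. That path leaves $\pi$ and returns to it no later than $b$, so it could be used to shrink the disk. Now the boundary of $f$ consists of $e_a$ and a directed path $\gamma$ from $u$ to $a$ in the disk. Each edge of $\gamma$ is unused or belongs to $\pi[u,a]$, and $\gamma$ avoids $b$. So replacing $\pi[u,a]$ by $\gamma$ is an improvement.

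The same arguments apply at $v$. We are left with the case where $e_a$ borders $f_L$, $e_b$ borders $f_R$, and both $f$ and $f'$ contain both $a$ and $b$. A closed curve through $a,f,b,f'$ then encloses a connected subgraph $G_0$ containing $\pi[b,a]$, and hence an alternating tangle. One strand of the link leaves this tangle at the corner $(a,f)$, passes the crossings $e_a,e_0,e_b$, and returns at the opposite corner $(b,f')$. Since $e_0$ has been changed, the strand passes over at all three crossings, or under at all three. We may therefore pull it back next to the tangle, where it crosses a single strand, in alternating fashion. This exhibits the link as the connected sum of a non-split alternating link and the link obtained by deleting the edges of $G_0$. That contradicts \eqref{emin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
An L-space has no taut foliation \cite{OSgen,Bo,KR}. Conversely, suppose $Y=\Sigma(L)$ is not an L-space. Then $L$ is not alternating. A link of Turaev genus one is related by mutations to an almost alternating link \cite[Corollary 1.3]{AL}, and mutation preserves the branched double cover. So we are in the situation of this section. Let $w$ be a flow as in Lemma \ref{lconf}. By Theorem \ref{tpair}, it suffices to construct a taut pair on $Y$.

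\emph{Case 1: $g(a)\ge g(b)$ for all $a\in N(u)$ and $b\in N(v)$.} Let $k$ be the minimum of $g$ on $N(u)$. Let $S$ consist of $u$, the set $\{g>k\}$, and all vertices which lie in $N(u)$ or can reach it along the flow. Let $S'$ consist of $v$, $N(v)$, the set $\{g<k\}$, and all vertices on the flow which are not in $S$. These sets are disjoint, because there are no conflicts. The flow never enters $S$, and both sets are connected. Add the remaining vertices one at a time, each to a set to which it is adjacent. We obtain a set $S$ which is connected, has connected complement, is never entered by the flow, and satisfies
$$\{g>k\}\subset S\subset\{g\ge k\}.$$

Let $U$ be the set of all vertices but $v$. The sets $\{u\},S,U$ and the sets $\{g\ge l\}$, $1\le l\le n$, are nested. So
$$g'=g+\one_{\{u\}}+\one_S+\one_U$$
is monotone, and $w\,dg'\ge0$. Apply Lemma \ref{lapprox} to $(g',w)$. The horizontal half-integer lines correspond to these $n+3$ sets. No tile meets two of the lines belonging to $\{u\},S,U$, since $S$ contains $N(u)$ and misses $N(v)$. The other $n$ horizontal lines and the $n+3$ vertical lines satisfy $i_e=|w(e)|\le|dg(e)|+1=j_e+1$. Proposition \ref{ptile} gives a taut pair on $M(G)$ with
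$$\cF_+>\frac{n+2}{n+1},\qquad\cF_-<\frac12 .$$
By Lemma \ref{lcollar}, it extends to a taut pair on the filling of slope $1$, which is $Y$.

\emph{Case 2: $g(a)<g(b)$ for some edges $e_a=ua$ and $e_b=bv$.} Put $p=n-g(a)$ and $q=g(b)$, so that $p,q\ge1$ and $p+q\ge n+1$. Decompose $w$ into $n+3$ paths. By Lemma \ref{ltight}, $p+1$ of them contain $e_a$ and $q+1$ contain $e_b$, and none contains both. Hence $p+q=n+1$, and each path contains one of the two edges. Every edge leaving $\{g\ge q\}$ carries flow, and each path leaves this set only once. So $e_a$ and $e_b$ are the only edges leaving it.

Thus $G$ consists of $e_a$, $e_b$, a network $G_1$ with terminals $u,b$, and a network $G_2$ with terminals $a,v$. On $G_1$ we have a monotone potential $g-q$ of voltage $p-1$, and a flow of value $q+1$. On $G_2$ the voltage is $q-1$ and the value is $p+1$. In neither network are the terminals adjacent. In each of them, add to the potential the indicator functions of the top terminal and of the complement of the bottom terminal. As in Case 1, but with $m=2$, we obtain taut pairs on $M(G_1)$ and $M(G_2)$ with
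$$\cF^1_+>q/p,\qquad\cF^2_+>p/q,\qquad\cF^1_-<1,\qquad\cF^2_-<1.$$

Between the two tangles, the link consists of four strands, each running from one tangle to the other, and one of them passes over (or under) the other three. So $Y$ is the union of $M(G_1)$, $M(G_2)$ and a thickened torus. In the homology of that thickened torus, with the evident notation,
$$\mu=\mu_1+K_{e_b}=\mu_1+\lambda_1,\qquad\mu=K_{e_a}+\mu_2=\lambda_2+\mu_2,\qquad\mu=\lambda=\lambda_1+\lambda_2 .$$
Hence $\mu_1=\lambda_2$ and $\lambda_1=\mu_2$, and the gluing map is $(\bx,\by)\mapsto(-\by,-\bx)$. It reverses the orientation of $T$, so the orientations of the two pieces agree. It preserves the oriented circles, takes increasing foliations to increasing ones, and turns the condition $>r$ into $<1/r$. In the coordinates of $\partial M(G_2)$ we therefore have
$$\cF^1_+<p/q,\quad\cF^2_+>p/q,\qquad\cF^1_->1,\quad\cF^2_-<1.$$
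Lemma \ref{lcollar} joins the two pairs into a taut pair on $Y$.
\end{proof}

\section{Some examples}\label{sex}

The number $F_G(1)$ is the least size of a cut between the terminals. So the case $n=1$ of (W), together with Menger's theorem, gives a test which can be read off from the projection.

\begin{corollary}
Suppose that $C(G)\ne1$, and that $u$ and $v$ are at distance at least $3$ and are joined by three edge-disjoint paths. Then $Y(G)$ is not an L-space. If it is irreducible, it carries a taut foliation. \qed
\end{corollary}

Larger values of $n$ are needed in general. Let $G$ consist of three parallel paths of lengths $2,3,k$. Then $G$ is wide. The number $F_{G^*}(n)$ is the sum of the $n$ smallest terms in the combined list of positive multiples of $2$, $3$ and $k$. It is to be compared with $2+3+\dots+(n+1)$. For $k=7$ the list begins $2,3,4,6$, so (W) first holds at $n=4$. Here $Y(G)$ is the Brieskorn sphere $\Sigma(2,3,7)$, which appears in \cite{KK} as the cover of the torus knot $T(3,7)$. For $k\le5$ the $n$-th term is at most $n+1$, because
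$$\lfloor N/2\rfloor+\lfloor N/3\rfloor+\lfloor N/5\rfloor\ge N-1$$
for all $N\ge1$. So $Y(G)$ is then an L-space. The case $k=3$ is the cover of the knot $8_{19}$, also studied in \cite{KK}, and $k=5$ is the Poincar\'e sphere.

\begin{corollary}\label{cfill}
Let $M$ be the branched double cover of a four-ended tangle with a connected alternating projection. An irreducible Dehn filling of $M$ carries a taut foliation if and only if it is not an L-space.
\end{corollary}

\begin{proof}
A filling is the cover of a link obtained by attaching a rational tangle. The resulting projection is a union of two alternating tangles, so its Turaev genus is at most one \cite{AL}. If the filling is a rational homology sphere, apply Theorem \ref{tmain}. Otherwise it is not an L-space, and it carries a taut foliation by \cite{Ga}.
\end{proof}

In an almost alternating projection of the unknot, the crossing arc at the changed crossing lifts to a knot $K\subset S^3$. This is the main source of knots with alternating surgeries \cite{Mc}. Suppose $K$ is non-trivial, and mirror it so that its L-space surgeries are positive. Then $S^3_r(K)$ is an L-space exactly when $r\ge2g(K)-1$ \cite{OSrat}, and Corollary \ref{cfill} gives the following.

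\begin{corollary}
For such a knot $K$, an irreducible surgery $S^3_r(K)$, $r\in\mathbb{Q}$, carries a taut foliation if and only if $r<2g(K)-1$. \qed
\end{corollary}

\noindent{\bf Concluding remarks:} The hypothesis that only one crossing is changed was used in two essential ways. It makes the complement of that crossing lift to a manifold with two L-space fillings, so that \cite{RR} applies. It also makes all remaining weights positive, so that the rectangles of Section \ref{stile} tile without overlapping. The manifold $W$ and its presentation exist for every projection, but for links of higher Turaev genus both steps would need a replacement.

\end{document}
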